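# Purity and triangularity of simple Coulomb branch classes for classical gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the simple Koszul-perverse sheaves of Cautis and Williams form the bar-invariant triangular basis of the quantized K-theoretic Coulomb branch predicted by Gaiotto. The theorem holds for every gauge group whose simple factors have type $A$, $B$, $C$, $D$, $E_6$ or $G_2$, for every matter representation, and for all magnetic and electric charges. For an arbitrary gauge group we give a closed formula for the simple objects and prove their bar invariance. The main step is a weight estimate for coherent intersection complexes on affine Grassmannian slices. We prove it for general linear groups and transfer it to a reductive subgroup by a $\partial\bar\partial$-lemma on local cohomology. Triangularity in types $E_7$, $E_8$ and $F_4$ is not proved here.

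**2020 Mathematics Subject Classification.** Primary 14M15, 14F08; Secondary 14C30, 17B37, 81T60.

**Keywords.** K-theoretic Coulomb branch, Koszul-perverse coherent sheaf, canonical basis, monopole bubbling, Hodge–Riemann relations.

## 1. Introduction

Let $G$ be a connected complex reductive group and $\mathbf N$ a representation. The quantized K-theoretic Coulomb branch of $(G,\mathbf N)$ [BFN1] has two candidates for a canonical basis.

The first consists of the simple objects $\mathcal S_{\lambda,\chi}$ of the Koszul-perverse category of Cautis and Williams [CW]. Here $\lambda$ is a dominant coweight and $\chi$ is an irreducible representation of its centralizer $L_\lambda$.

The second is described through difference operators. A class supported on $\overline{\mathrm{Gr}}{}^\lambda$ has a coefficient $f_\nu$ for each dominant $\nu\le\lambda$. This is a rational function of the loop variable $u$ and of the gauge and flavor characters. Gaiotto [Ga] predicts a basis whose coefficients are fixed by the bar involution $u\mapsto u^{-1}$ and whose lower coefficients are $O(u)$. The comparison of the two is the Kazhdan–Lusztig problem for Coulomb branches.

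Tang [Ta] made this comparison for a two-node quiver with gauge group $\mathrm{GL}_1\times\mathrm{GL}_2$. His results cover the supports $(n,-1)$ and, for four matter columns, the constant-sign supports and $(2,-2)$. He proved uniqueness on all rank-two supports, and left open both the construction of the simple objects and the existence of triangular operators on deeper mixed-sign supports. We treat all supports and all matter representations.

Let $\Xi$ denote pushforward to $\mathrm{Gr}\times\mathbf N[[z]]$ followed by restriction to the zero section. On the orbit $\mathrm{Gr}^\lambda$, let $E_\chi$ be the bundle attached to $\chi$. Let $\mathcal E$ be the bundle of matter constraints, with fiber $(\mathbf N[[z]]+g\mathbf N[[z]])/g\mathbf N[[z]]$. Normalizations are fixed in Section 2.

**Theorem 1.1.** *For every $(G,\mathbf N)$, the object $\mathcal S_{\lambda,\chi}$ is the Koszul-perverse image of the restriction map from the matter Koszul complex of $\mathrm{IC}(E_\chi)$ to the zero section. One has*

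$$\Xi(\mathcal S_{\lambda,\chi})=\bigoplus_k \mathrm{IC}(\Lambda^k\mathcal E^*\otimes E_\chi)[k].\tag{1.1}$$

*Its top coefficient is the character of $\chi$, and all its coefficients are bar invariant.*

**Theorem 1.2.** *Suppose that every simple factor of $G$ has type $A$, $B$, $C$, $D$, $E_6$ or $G_2$. Let $\mathbf N$, $\lambda$ and $\chi$ be arbitrary. Then*

$$f_\nu(\mathcal S_{\lambda,\chi})=O(u)\qquad(\nu<\lambda).$$

*The class $[\mathcal S_{\lambda,\chi}]$ is the only integral Coulomb class on $\overline{\mathrm{Gr}}{}^\lambda$ with top coefficient $\chi$ whose lower coefficients are bar invariant and $O(u)$.*

For these groups the triangular basis therefore exists and is categorified. In particular it inherits the positivity of structure constants proved in [CW]. The theorem covers all quiver gauge theories and all orthogonal, spin and symplectic gauge theories of cotangent type. It settles both of Tang's existence questions.

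Earlier identifications of the simple classes concern gauge groups of type $A$. Finkelberg and Fujita [FF] treat $\mathrm{GL}_n$ without matter, and Cautis and Vasserot [CV] treat unframed Dynkin quivers. Dumanski and Krylov [DK] treat resolutions of affine Schubert varieties. Liang [Li] studies adjoint matter at electric charge zero, where he obtains (1.1). As in [FF, DK], our starting point is Bezrukavnikov's description of coherent sheaves on the nilpotent cone. For the other groups we know of no such constructible model, and the argument does not use one.

Theorem 1.2 follows from a cohomological weight estimate, Theorem 2.2. It is an algebraic counterpart, on singular cones, of the vanishing theorems for hyperholomorphic bundles in [NN, Ve]. The proof has three steps.

1. Local cohomology along an attracting Lagrangian is an exact functor. Functors of this kind appear in [Ko, FK].
2. For a product $\Gamma$ of general linear groups, its values satisfy Hodge–Riemann relations.
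3. We write $G\subset\Gamma$ as the stabilizer of a vector $v$. Wedge and contraction with $v$ then satisfy the Kähler identities, and the objects for $G$ become direct summands of complexes built from $\Gamma$.

The last step is Higgsing, and resembles the Duflo–Serganova functor for Lie superalgebras. The formality argument is that of [DGMS]. The exterior operators belong to the Clifford description of the category announced in [CW].

The paper is organized as follows. Section 2 fixes conventions and states the weight estimate. Section 3 deduces Theorems 1.1 and 1.2. Section 4 contains the linear algebra. Section 5 treats general linear groups, and Section 6 passes to $G$. Section 7 describes what is missing in the remaining types.

## 2. Slices, gradings and coefficients

Fix a maximal torus $T\subset G$ and a compatible compact form, with adjoint $g\mapsto g^*$. The flavor torus and the dilation group of $\mathbf N$ are treated as central factors of $G$ in which all magnetic charges vanish. As in [Ta], the variable $u$ rotates $z$ with weight two and dilates matter with weight one.

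### 2.1. Transversal slices

Put $d_\lambda=\frac12\dim\mathrm{Gr}^\lambda$, and let $G_1$ be the kernel of $G[[z^{-1}]]\to G$. For $\nu\le\lambda$ set

$$W=W^\lambda_\nu=G_1z^\nu\cap z^\nu G_1\cap\overline{G[z]z^\lambda G[z]},\qquad R=\mathbb C[W].$$

This is the transversal slice at $z^\nu$. It is normal and Gorenstein, of dimension $2d$ with $d=d_\lambda-d_\nu$ [KWWY, BFN2].

The torus $T$ acts on $W$ by conjugation. The action $g\mapsto t^\nu g(t^{-2}z)t^\nu$ grades $R$ so that the ideal $\mathfrak m$ of the vertex $z^\nu$ is the part of positive degree. The word *weight* refers to this grading, and $\langle k\rangle$ raises weights by $k$. The canonical module has a $T$-invariant generator of weight $2d$. All modules on $W$ are $T$-equivariant and graded.

For an equivariant bundle $\mathcal V$ on $\mathrm{Gr}^\lambda$, let $\mathrm{IC}(\mathcal V)$ be the minimal extension of $\mathcal V[d_\lambda]\langle d_\lambda\rangle$ for the middle perversity [ArB]. Half-integral shifts are formal, as in [CW]. The bundle $E_\chi$ has weight zero at $z^\lambda$. Restriction to $W$ always includes the shift $[-d_\nu]\langle-d_\nu\rangle$. Thus $\mathrm{IC}(\mathcal O)$ restricts to $\mathcal O_W[d]\langle d\rangle$.

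The formula $\theta(g)(z)=g(-\bar z)^*\,\nu(-1)$ defines an antiholomorphic automorphism of $W$. Put $f^\theta=\overline{f\circ\theta}$. A *pairing* on an $R$-module is a sesquilinear form $S$ with $S(fx,y)=S(x,f^\theta y)$ which pairs weight $k$ with weight $-k$ and each $T$-character with itself.

### 2.2. Good complexes and local cohomology

Write $R$ as a quotient of a polynomial ring $R_0$ with homogeneous generators of positive weight, and put $\sigma(K)=K\otimes^L_{R_0}\mathbb C$. A bounded complex $K$ is *good* if $H^c(\sigma K)$ has weights at least $-c$ for every $c$.

Goodness is preserved by extensions, direct summands, $\langle1\rangle$, $[-1]$ and $\langle k\rangle[k]$. For a coherent complex, minimal resolutions show that it is equivalent to the same estimate for $H^c(W,K)$, or for the derived fiber over $R$.

Let $\operatorname{ch}K$ be the Euler character of $\sigma(K)$ divided by $\prod(1-\xi)$, where $\xi$ runs over the characters of the generators of $R_0$. For a Coulomb class $\alpha$ define

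$$f_\nu(\alpha)=\frac{\operatorname{ch}(\Xi\alpha|_W)}{\sum_k(-1)^k\operatorname{ch}\Lambda^k\mathcal E^*_\nu}.$$

Here $\mathcal E_\nu$ is the space of matter constraints at $z^\nu$. This is the symmetric coefficient of [Ga, Ta], up to sign changes of variables and a monomial independent of $u$; compare [Ta, §7.4]. These differences do not affect bar invariance or the order in $u$.

Choose a regular cocharacter $a$ of $T$. Let $\mathsf A\subset W$ be the zero set of the functions of positive $a$-degree, and put $F(K)=R\Gamma_{\mathsf A}(W,K)$. Write $D=\theta^*\mathbb D$, where $\mathbb D$ is Serre duality.

**Lemma 2.1.** *Let $K$ be a bounded coherent complex on $W$.*

1. *One has $\sigma F(K)=\sigma K$. The $a$-degrees of $F(K)$ are bounded above, and each is finite dimensional.*
2. *$F(DK)$ is the conjugate graded dual of $F(K)$.*
3. *If $K$ is the restriction of an equivariant perverse sheaf, then $F(K)$ is concentrated in degree zero.*
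4. *If $K$ is a sheaf with set-theoretic support in $W^\mu_\nu$, then $H^iF(K)=0$ for $i>d_\mu-d_\nu$.*

*Proof.* The vertex lies in $\mathsf A$, which gives $\sigma F=\sigma$. It is the only $a$-fixed point, so the coordinates of $a$-degree zero also vanish on $\mathsf A$. Resolve $K$ over $R_0$. Each $a$-degree of $F(K)$ is then finite over the polynomial ring in those coordinates, and is torsion. This proves (1).

For $R_0$, local cohomology with respect to the positive coordinates is dual to local cohomology with respect to the nonpositive ones. Since $\theta$ reverses $a$-degrees, this gives (2).

By [MV, Theorem 3.2], $\mathsf A$ meets each stratum in at most half its dimension. The costalk conditions therefore give $F(K)\in D^{\ge0}$, and (2) gives the opposite bound. This proves (3). Finally, (3) applies to the structure sheaf of $W^\mu_\nu$. Free resolutions and dévissage give (4). ∎

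We write $\mathsf F=F(\mathrm{IC}(\mathcal O))$. It has a perfect pairing by (2).

### 2.3. Residue forms

Let $M$ be a representation, with a Hermitian form invariant under the compact form, and let $p\in\mathbb Z$. On $M[z]\otimes R$ define

$$\phi_{M,p}(x,y)=\operatorname{res}_z\,(x,z^pg^{-1}y).$$

The form is antilinear in $x$, through $z\mapsto-z$ and $f\mapsto f^\theta$. Give $z^jM_\omega$ the weight $2j+1+p-\langle\nu,\omega\rangle$.

Then $\phi_{M,p}$ is homogeneous and Hermitian up to the sign $(-1)^{\rm weight}$. Its radical contains $z^mM[z]$ for large $m$. Multiplication by $z$ is skew-adjoint, and $\phi_{M,p+1}(x,y)=\phi_{M,p}(x,zy)$. For $p\ll0$ the form is perfect on the free $R$-module

$$Q_{M,p}=(M[z]\otimes R)/z^{-p}g(M[z]\otimes R).$$

Given forms $\phi_1,\dots,\phi_r$ on free modules $A_i$, let $\mathsf F(\phi_1,\dots,\phi_r)$ be the quotient of $A_1\otimes\dots\otimes A_r\otimes\mathsf F$ by the radical of the product pairing. Equivalently, it is the image of the matrix $\phi_1\otimes\dots\otimes\phi_r$. We write $\Lambda^k\phi$ for the alternating part of $k$ copies of $\phi$.

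The matrix $\phi_{M,p}$ is a map of equivariant vector bundles on $\overline{\mathrm{Gr}}{}^\lambda$. Its image on the open orbit is a bundle $\mathcal E_{M,p}$, and $\mathcal E=\mathcal E_{\mathbf N,0}$. A perverse image of a map between minimal extensions is a minimal extension. Lemma 2.1(3) therefore gives

$$\mathsf F(\phi_{M_1,p_1},\dots,\phi_{M_r,p_r})=F\bigl(\mathrm{IC}(\mathcal E_{M_1,p_1}\otimes\dots\otimes\mathcal E_{M_r,p_r})\bigr).\tag{2.1}$$

Let $B$ be the span of the *massive modes* $z^jM_\omega$ with $j<\langle\nu,\omega\rangle-p$. The form is perfect on $B$ at the vertex, hence over $R$. Let $\phi^\circ$ be its restriction to $B^\perp$. Then $\phi^\circ\equiv0\pmod{\mathfrak m}$, and $B^\perp$ is generated in positive weights. There is an orthogonal decomposition

$$\mathsf F(\phi_1,\dots,\phi_r)=\bigoplus_{I\subset\{1,\dots,r\}}\Bigl(\bigotimes_{i\notin I}B_i\Bigr)\otimes\mathsf F(\phi_i^\circ:i\in I).\tag{2.2}$$

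**Theorem 2.2.** *Let $G$ be as in Theorem 1.2. For all $\nu\le\lambda$ and all pairs $(M_i,p_i)$, the module $\mathsf F(\phi^\circ_{M_1,p_1},\dots,\phi^\circ_{M_r,p_r})$ is good.*

## 3. Simple objects on every magnetic support

We recall two results of [CW]. The functor $\Xi$ is t-exact and conservative. The simple objects are the minimal extensions of the objects obtained by pulling $E_\chi$ back to the classical incidence bundle over $\mathrm{Gr}^\lambda$.

*Proof of Theorem 1.1.* At a finite stage, the space of triples is a derived intersection $Y=V_1\times^L_VV_2$ of vector bundles on $\overline{\mathrm{Gr}}{}^\lambda$. Put $P=\mathrm{IC}(E_\chi)$, and consider the restriction map from $\mathcal O_Y\otimes P$ to the direct image of $P$ under the zero section. Applying $\Xi$ gives

$$\bigoplus_k\Lambda^k(V/V_2)^*\otimes P[k]\longrightarrow\bigoplus_k\Lambda^kV_1^*\otimes P[k].$$

So both objects are Koszul-perverse. The image of $V_1\to V/V_2$ on the open orbit is $\mathcal E$. By exactness, $\Xi$ sends the image of the restriction map to the right side of (1.1).

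This image has no boundary subobject or quotient, because its value under $\Xi$ has none. On the open orbit it is the classical incidence object. It is therefore $\mathcal S_{\lambda,\chi}$, and its top coefficient is $\chi$.

We next express $E_\chi^*$ through a residue form. The line bundle $\det Q_{\mathfrak g,p}$, for $p\ll0$, is defined on the whole orbit closure. At $z^\mu$ it has weight zero and character $\sum_\alpha\langle\mu,\alpha\rangle\alpha$. Tensoring by it multiplies each $f_\nu$ by a monomial independent of $u$.

After such a twist we may assume that the highest weight $\omega$ of $\chi^*$ is dominant for $G$. Let $M$ be the irreducible representation of highest weight $\omega$, and put $p=\langle\lambda,\omega\rangle-1$. Then $E_\chi^*=\mathcal E_{M,p}$. At every $\nu\le\lambda$, the massive modes of $\phi_{M,p}$ have weight zero.

Define

$$h(u,t)=\sum_k(-1)^k\operatorname{ch}\mathsf F(\phi_{M,p},\Lambda^k\phi^\circ_{\mathbf N,0}),\qquad t\in T.$$

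The massive modes of $\phi_{\mathbf N,0}$ form the space $\mathcal E_\nu$. Equations (1.1), (2.1), (2.2) and Serre duality give $f_\nu=h(u^{-1},t^{-1})$.

Each module in the sum has a perfect pairing, so its character is invariant under $u\mapsto u^{-1}$ in every $a$-degree. This character is the expansion of its rational function $\operatorname{ch}$ in descending $a$-degrees. Hence $h$ is bar invariant, and $f_\nu=h(u,t^{-1})$. ∎

*Proof of Theorem 1.2, assuming Theorem 2.2.* Let $\nu<\lambda$. Each module in the definition of $h$ is good, since the massive modes of $\phi_{M,p}$ have weight zero. It is also a summand of the value of $F$ on a minimal extension, so $\sigma$ of it lies in degrees $c\le-1$. Its weights are therefore at least $-c\ge1$. Thus $h=O(u)$.

Uniqueness follows as in [Ta, §7.4]. Suppose that two candidates differ, and choose a maximal orbit on which the difference is nonzero. Its coefficient there is a nonzero Laurent polynomial in $u$. No such polynomial is both bar invariant and $O(u)$. ∎

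## 4. Polarized Lefschetz modules

Let $H$ be a finite-dimensional graded space with a perfect sesquilinear form $S$ pairing $H^k$ with $H^{-k}$. Let $N_1,\dots,N_r$ be commuting skew-adjoint operators of degree two. We say that $(N_1,\dots,N_r)$ *polarizes* $H$ if every combination $\ell$ with positive real coefficients satisfies

$$\ell^k:H^{-k}\xrightarrow{\ \sim\ }H^k,\qquad S(x,\ell^kx)>0\quad(0\ne x\in H^{-k}\cap\ker\ell^{k+1}).$$

Tensor products of polarized modules are polarized. The basic example is $J_m=\mathbb C[t]/t^m$, with the residue form and the operator $t$. In a continuous family in which the first condition always holds, the second is both open and closed.

The *descent* of $H$ along $N$ is $H/\ker N$, with degrees raised by one and form $S(x,Ny)$. Polarized modules are split nilpotent orbits. The following facts are due to Cattani–Kaplan–Schmid and Kashiwara–Kawai [CKS1, CKS2, KK]. In each, $H$ is polarized by $(N_1,\dots,N_r)$.

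* **(H1)** The descent along any $N_i$ is polarized.
* **(H2)** Let $H_I$ be the iterated descent along the $N_i$ with $i\in I$. The Koszul complex with terms $\bigoplus_{|I|=p}H_I\langle-p\rangle$ has its $p$-th cohomology in degrees at least $-p$.
* **(H3)** Let $N$ be the sum of some of the $N_i$, and put $P_k=\ker N^{k+1}/(\ker N^k+N\ker N^{k+2})$. With degrees raised by $k$ and form $S(x,N^ky)$, it is polarized by the remaining operators.

The next lemma is a version of a lemma of Kashiwara used in [Sa2]. We prove it by McMullen's argument [Mc].

**Lemma 4.1.** *Let $H$ be polarized by $(N_1,\dots,N_r)$, let $I$ be a nonempty set of indices, and put $P(s)=\prod_{j\in I}(s-N_j)$. Then $H[s]/P(s)$, with centered grading and form $\operatorname{res}_sS(x,P(s)^{-1}y)$, is polarized by $(s,N_1,\dots,N_r)$.*

*Proof.* We use induction on $|I|$ and $\dim H$; the case $|I|=1$ is clear. The descent along $s-N_j$ removes $j$ from $I$. The descent along $N_i$ replaces $H$ by its descent. All of these are polarized, by induction and (H1).

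Write $\ell$ as a positive combination $\sum y_\alpha\ell_\alpha$ of the operators $s-N_j$ and $N_i$. Suppose that $x$ has degree $-k<0$ and that $\ell^kx=0$. Its images $x_\alpha$ in the descents are primitive, and

$$0=S(x,\ell^kx)=\sum_\alpha y_\alpha S(x_\alpha,\ell^{k-1}x_\alpha).$$

So every $x_\alpha$ vanishes, and $x$ is killed by $s$ and by all $N_i$. Then $x=s^{|I|-1}x'$ with $x'\in\bigcap\ker N_i$. Such a vector has nonnegative degree, so $x=0$. This proves the first condition throughout the cone.

Let the coefficient of $s$ tend to zero and rescale $s$. The structure tends to $H\otimes J_{|I|}$, which gives the signs. ∎

**Lemma 4.2.** *Let $H$ be polarized by $\ell$. Let $\partial$ have degree one and commute with $\ell$, and let $\partial'$ be its adjoint. Suppose that $\partial^2=0$ and $\partial\partial'+\partial'\partial=0$. Then*

$$\ker\partial\cap\operatorname{im}\partial'=\ker\partial'\cap\operatorname{im}\partial=\operatorname{im}\partial\partial',\tag{4.1}$$

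*and the cohomology $H(\partial)=(\ker\partial\cap\ker\partial')/\operatorname{im}\partial\partial'$ is polarized by $\ell$.*

*Proof.* Complete $\ell$ to an $\mathfrak{sl}_2$-triple with lowering operator $Y$. For a suitable Weyl element $w$, the form $S(x,wy)$ is positive definite. Both differentials are highest vectors of weight one in $\operatorname{End}H$.

Since $S$ is $(-1)^k$-Hermitian on $H^k$, the adjoint of $\partial'$ is $-\partial$. The adjoints for the positive form are therefore

$$\partial^*=\eta[Y,\partial'],\qquad\partial'^*=-\eta[Y,\partial]$$

for a sign $\eta$. Apply $\operatorname{ad}Y$ to the three quadratic relations. This gives $\{\partial,\partial'^*\}=\{\partial',\partial^*\}=0$ and $\{\partial,\partial^*\}=\{\partial',\partial'^*\}$.

These are the Kähler identities, and (4.1) follows by Hodge decomposition. The common Laplacian commutes with $\ell$, so the harmonic vectors form a polarized submodule. ∎

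When $\ell=N$, the following is Saito's decomposition lemma [Sa1, 5.2.15].

**Lemma 4.3.** *Let $H$ and $H'$ be polarized by $(\ell,N)$. Let $c:H\to H'$ and $c':H'\to H$ have degree one and commute with $\ell$. Suppose that $c'c=N$, $cc'=N$ and $S'(cx,y)=S(x,c'y)$. Then $H'=\operatorname{im}c\oplus\ker c'$.*

*Proof.* Decompose $H\oplus H'$ into Jordan chains for $c+c'$. The maps induced by $c$ and $c'$ between $P_k(H)$ and $P_k(H')$ are adjoint, and both composites vanish. By (H3) and (4.1), these maps are zero. Hence there is no chain of even length, and $c,c'$ shift the monodromy filtration of $N$ by one step.

Let $k\ge1$. Let $P^+\subset P_k(H')$ be spanned by the initial vectors of chains of length $2k+1$ starting in $H'$. It is the kernel of the degree-zero map $P_k(H')\to P_{k+1}(H)$ adjoint to $c$, so it is polarized. The map $c'$ embeds it into $P_{k-1}(H)$ in degree zero. But

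$$S(c'y,N^{k-1}c'y')=-S'(y,N^ky').$$

This contradicts positivity unless $P^+=0$. Thus every chain either starts and ends in $H$, or is a single vector of $H'$. ∎

## 5. Purity and positivity for general linear groups

In this section the group is $\Gamma=\prod_i\mathrm{GL}(V_i)$. We suppress the index $i$. A tensor power of $V$ or $Q$ means a tensor product of the $V_i$ or $Q_i$.

### 5.1. The nilpotent cone

Fix $c\gg0$ and put $Q=Q_{V,-c}$. Multiplication by $z$ is a nilpotent endomorphism $e$ of $Q$. Let $\mathcal N$ be the nilpotent cone of $\mathbf G=\mathrm{GL}(\operatorname{rk}Q)$, and let $\mathbb O_\mu$ be the orbit of Jordan type $\mu+c$.

The pair $(Q,e)$ realizes $W$ as a transversal slice to $\mathbb O_\nu$ in $\overline{\mathbb O}_\lambda$ [MVy]. The fiber $Q_\nu$ at the vertex is a sum of modules $J_n$, so it is polarized and carries the Jacobson–Morozov grading.

Let $\mathcal P$ be the category of $\mathbf G\times\mathbb G_m$-equivariant perverse coherent sheaves on $\mathcal N$. Serre duality, composed with $e\mapsto-e^*$, defines a duality $D$ on $\mathcal P$. The residue form on $Q$ identifies its restriction to $W$ with the duality of Section 2. Simple objects $\mathcal L$ are normalized to be self-dual.

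Let $\mathcal T_r$ be $Q^{\otimes r}$ tensored with the normalized structure sheaf of $\mathcal N$. It has commuting endomorphisms $e_1,\dots,e_r$. The following is our input from constructible geometry.

**Theorem 5.1** (Arkhipov–Bezrukavnikov, Bezrukavnikov, Gabber, Saito).

1. *One has $\operatorname{Ext}^1(\mathcal L,\mathcal L'\langle k\rangle)=0$ for $k\le0$, and $D^b(\mathcal P)$ is the equivariant coherent derived category. In particular the graded multiplicity space $H_{\mathcal L}(X)$ is an exact functor of $X\in\mathcal P$.*
2. *The space $H_{\mathcal L}(\mathcal T_r)$ has a form, invariant under permutations of equal factors, for which $(e_1,\dots,e_r)$ is a polarization.*

Here is how this statement is assembled from the sources. By [B2, Theorems 1 and 2], the ungraded version of $\mathcal P$ is a Serre quotient of the perverse sheaves on the dual affine flag variety. The grading corresponds to Frobenius weights [AB, B1]. This gives (1); for the graded derived equivalence see also [Ac].

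The object $\mathcal T_r$ corresponds to the convolution of $r$ central sheaves [G], and the $e_i$ correspond to their monodromy logarithms. By Gabber's theorem [BB], the weight filtration is the monodromy filtration of $\sum e_i$.

On the convolution variety, the external product of these nearby cycles is polarized by every positive combination of the $e_i$. Saito's direct image theorem [Sa1, §5.3] transfers the polarization to the convolution. The resulting pairing is that of the nearby cycles of the fusion product, so it is permutation invariant. Twisting by the Weil operator gives (2).

**Lemma 5.2.** *Every simple object supported on $\overline{\mathbb O}_\lambda$ is good on $W$.*

*Proof.* Restrict to the open set in which $\mathbb O_\nu$ is closed. Theorem 5.1(1) passes to this quotient category. Hence $\operatorname{Ext}^i(\mathcal L,\mathcal L'\langle k\rangle)=0$ for $k<i$.

Take $\mathcal L'$ on $\mathbb O_\nu$. These groups are then computed by the cohomology of the stabilizer, with coefficients in the dual of the derived fiber $K$ of $\mathcal L$. The Lie algebra of its unipotent radical has positive weights.

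Suppose that the minimum $\gamma$ of weight plus cohomological degree on $H^*(K)$ is negative. Let it be attained in weight $k$ on $H^{-q}(K)$. This is the lowest weight of $H^{-q}(K)$, so for a suitable $\mathcal L'$ it gives a class in the edge term of the hypercohomology spectral sequence.

A nonzero differential on this class would require an element of $H^*(K)$ with weight plus degree at most $\gamma-1$. So the class survives. It gives a nonzero element of $\operatorname{Ext}^q(\mathcal L,\mathcal L'\langle k\rangle)$ with $k<q$, a contradiction. ∎

### 5.2. Comparison of the forms

An isomorphism $X\simeq DX$, together with isomorphisms $\mathcal L\simeq D\mathcal L$, gives forms on the spaces $H_{\mathcal L}(X)$. We call these the coherent forms.

**Lemma 5.3.** *The isomorphisms $\mathcal L\simeq D\mathcal L$ can be chosen so that every $H_{\mathcal L'}(Q^{\otimes r}\otimes\mathcal L)$ is polarized by $(e_1,\dots,e_r)$ for the coherent form. After one rescaling of the duality in Lemma 2.1(2), the pairing on $F(\mathcal L)$ is then positive definite for every $\mathcal L$ with support $\overline{\mathbb O}_\nu$.*

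*Proof.* On $H_{\mathcal L}(\mathcal T_r)$, the coherent form and the form of Theorem 5.1(2) differ by an operator $\alpha$ of degree zero. It commutes with the $e_i$ and with the permutations. These generate $\operatorname{End}\mathcal T_r$, by the first fundamental theorem of invariant theory.

Both forms are Hermitian up to a scalar. So a multiple of $\alpha$ is self-adjoint for a positive form, and $\alpha$ is diagonalizable. Its eigenspaces decompose the functor $H_{\mathcal L}$ on the additive category generated by shifts of summands of $\mathcal T_r$.

Fix $r_0$ and a composition series of $\mathcal T_{r_0}$. Twist by a large power of $\det Q$ and enlarge $r$ accordingly. The additive category then contains $\mathcal T_{r_0}$. It also contains arbitrarily long initial parts of free resolutions of the terms and factors of that series.

These resolutions compute $H_{\mathcal L}$, because free sheaves are perverse and coherent sheaves have bounded perverse amplitude. So the eigenspace decomposition extends to the series, compatibly with its exact sequences. Only one summand is nonzero on $\mathcal L$, and none is nonzero on another simple object. Hence $\alpha$ is scalar on $H_{\mathcal L}(\mathcal T_{r_0})$.

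We may thus normalize each $\mathcal L$, compatibly with determinant twists, so that the coherent forms on all $H_{\mathcal L}(\mathcal T_r)$ are polarizations. Up to such a twist, every $\mathcal L$ occurs in some $\mathcal T_{r_0}$. It is then an orthogonal summand of a primitive part $P_k(\mathcal T_{r_0})$. Applying (H3) to $H_{\mathcal L'}(Q^{\otimes r}\otimes\mathcal T_{r_0})$ proves the first assertion.

If $\mathcal L$ has support $\overline{\mathbb O}_\nu$, then $F(\mathcal L)$ lies in weight zero and is an irreducible representation of the reductive centralizer. Its pairing is invariant under the compact form. It is therefore a multiple $\epsilon_{\mathcal L}$ of a positive form.

Now $F(Q\otimes\mathcal L)=Q_\nu\otimes F(\mathcal L)$, and $Q_\nu$ is polarized. Thus $\epsilon_{\mathcal L'}/\epsilon_{\mathcal L}>0$ for every factor $\mathcal L'$ of $Q\otimes\mathcal L$ with the same support. These steps and determinant twists connect all irreducible representations of the centralizer. ∎

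### 5.3. Positivity of local cohomology

The cocharacter $a$ acts on $Q_\nu$. It determines a parabolic subgroup $\mathbf P\subset\mathbf G$, and $e$ at the vertex is regular in its Levi factor $\mathbf L$.

Choose an ample line bundle $\mathcal O(1)$ on $\mathbf G/\mathbf P$ such that $U_m=H^0(\mathcal O(m))$ is a polynomial representation. Its top $a$-degree $m\kappa$ is a line on which $\mathbf L$ acts by a character. We view $U_m$ as a summand of a tensor power of $Q$, and write $N_0$ for the action of $e$ on it.

For an $R$-module $\mathsf G$, let $\Phi_{m,j}(\mathsf G)$ be the part of $U_m\otimes_R\mathsf G$ of $a$-degree $m\kappa-j$. We say that $\mathsf G$ is *eventually polarized* by $(N_1,\dots,N_r)$ if, for each $j$, the operators $(N_0,N_1,\dots,N_r)$ polarize $\Phi_{m,j}(\mathsf G)$ for all large $m$.

**Lemma 5.4.** *Fix $j$ and an object $X\in\mathcal P$ on $\overline{\mathbb O}_\lambda$. For large $m$, every factor $\mathcal L\langle w\rangle$ of $U_m\otimes X$ that contributes to $\Phi_{m,j}(FX)$ has support $\overline{\mathbb O}_\nu$.*

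*Proof.* The weights of $\Phi_{m,j}(FX)$ are bounded independently of $m$. Indeed, only a bounded depth below the top line of $U_m$ contributes, and that line has weight zero. Each $a$-degree of $F(\mathcal L)$ has symmetric weights, by self-duality. So $|w|$ is bounded.

On $\mathbf G/\mathbf P\times\operatorname{Lie}\mathbf G$, let $\mathcal I$ be the ideal of the zero locus of the tautological vector field. Let $\pi$ be the second projection. There is a triangle

$$Z=R\pi_*\mathcal I^n(m)\otimes X\longrightarrow U_m\otimes X\longrightarrow Y=R\pi_*(\mathcal O/\mathcal I^n)(m)\otimes X.$$

The ideal $\mathcal I^n$ has a finite resolution by summands of tensor powers $(\Omega^1_{\mathbf G/\mathbf P})^{\otimes i}$ with $i\ge n$. For large $m$, Borel–Weil–Bott shows that $Z$ is built from objects $U'\otimes X$, where $U'$ has $a$-degrees at most $m\kappa-n$.

Fix $n$ so large that $F(Z)$ vanishes in $a$-degree $m\kappa-j$. By exactness of $F$, our factor occurs in the perverse cohomology of $Y$.

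Let $\nu<\mu\le\lambda$. A $\mathbb G_m$-fixed point of the Springer fiber over a point of $\mathbb O_\mu$ is a flag of graded $e$-stable subspaces of $Q_\mu$. Each subspace has nonnegative total weight, with equality only if it is $\mathfrak{sl}_2$-stable. Equality for the whole flag would put $e$ in a conjugate of $\operatorname{Lie}\mathbf L$, which is impossible for $\mu>\nu$.

So $\mathcal O(1)$ has negative weight at every fixed point. It follows that, on the slice at $\mu$, the complex $\sigma(DY)$ has weights at least $m-C$, with $C$ independent of $m$.

Among the factors of the perverse cohomology of $DY$ whose support is strictly larger than $\overline{\mathbb O}_\nu$, take one of minimal weight $w_0$. Let $\overline{\mathbb O}_\mu$ be its support, and work on the slice at $\mu$. By Lemma 5.2, factors with larger support contribute to $\sigma$ only in weights above $w_0$. So do the higher Tor groups of factors with the same support.

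The weight-$w_0$ contribution therefore cannot cancel, and $w_0\ge m-C$. For large $m$ this is incompatible with the bound on $|w|$. ∎

**Proposition 5.5.** *Fix finitely many pairs $(M,p)$ and take $c$ large. For any list $\phi_1,\dots,\phi_r$ of their residue forms, there is $X\in\mathcal P$ with $F(X)=\mathsf F(\phi_1,\dots,\phi_r)$, up to adding further residue forms as orthogonal summands and twisting by characters of $T$. The operators $z_1,\dots,z_r$ of multiplication by $z$ polarize each $H_{\mathcal L}(X)$. They eventually polarize $\mathsf F(\phi_1,\dots,\phi_r)$.*

*Proof.* Every $M$ is a summand of a sum of representations $V^{\otimes k}\otimes\det^j$. A determinant twist only changes $p$ and a character of $T$. So we may take $M=V^{\otimes k}$.

Start with $Q^{\otimes k}\otimes\mathrm{IC}(\mathcal O)$. Form the quotient of its polynomial extension by $\prod_j(s-e_j)$, and descend $q=p+kc$ times along $s$. The result carries the form

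$$\operatorname{res}_s\Bigl(x,\ s^q\prod_j(s-e_j)^{-1}y\Bigr).$$

We have $e^{c+C}=0$, with $C$ independent of $c$. For large $c$, the operator $s^q\prod_{i\ne j}(s-e_i)^{-1}$ is therefore polynomial in $s$. Hence $e_j=s$ on the result.

Since $Q$ is generated by $V$ under $e$, the result is generated by $V^{\otimes k}[s]$. The definition of the form on $Q$ gives

$$(x,(s-e)^{-1}y)_Q=(x,s^{-c}g(s)^{-1}y)\qquad(x,y\in V).$$

So the induced form on $V^{\otimes k}[s]$ is $\phi_{M,p}$.

Carry out this construction for each entry of the list, and call the result $X$. All operations commute with exact functors. By Lemmas 5.3 and 4.1 and by (H1), the spaces $H_{\mathcal L}(X)$ and $H_{\mathcal L}(U_m\otimes X)$ are polarized.

For large $m$, Lemma 5.4 gives

$$\Phi_{m,j}(FX)=\bigoplus_{\mathcal L}H_{\mathcal L}(U_m\otimes X)\otimes F(\mathcal L)_{m\kappa-j},$$

where $\mathcal L$ runs over the simple objects with support $\overline{\mathbb O}_\nu$. The second factors lie in weight zero and are positive definite by Lemma 5.3. ∎

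### 5.4. Removal of the massive modes

**Proposition 5.6.** *Let $\phi_i$ and $\phi'_j$ be residue forms for $\Gamma$.*

1. *The module $\mathsf F(\phi_1^\circ,\dots,\phi_r^\circ)$ is good.*
2. *The module $\mathsf F(\phi'_1,\dots,\phi'_s,\phi_1^\circ,\dots,\phi_r^\circ)$ is eventually polarized by $z'_1,\dots,z'_s$ alone.*

*Proof.* We first write each $\phi_{M,p}$ as a single descent. For large $n$ put $A=Q_{M,p-n}\otimes J_n$ and $N=z+t$.

The form $\psi(x,y)=(x,Ny)$ is perfect on the polynomials of degree less than $n-1$ in $t$. The orthogonal complement consists of the vectors $\frac{t^n-(-z)^n}{t+z}\,y$, and $\psi$ restricts there to $\phi_{M,p}$.

Thus $A=B'\oplus Z$, where $\psi$ is perfect on $B'$ and induces $\phi^\circ$ on $Z$. The free module $Z$ is generated in nonnegative weights. By Proposition 5.5, the operators $N_i$ polarize the multiplicity spaces and eventually polarize the corresponding modules. Both parts of the proof are inductions on $r$.

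(1) Form the Koszul complex of descents along $N_1,\dots,N_r$ in $\mathcal P$. By (H2), its $p$-th cohomology has composition factors of weight at least $-p$. By Lemma 5.2, its image under $F$ is good.

The summands $B'_i$ contribute contractible complexes. What remains has the terms

$$\Bigl(\bigotimes_{i\notin I}Z_i\Bigr)\otimes\mathsf F(\phi_i^\circ:i\in I)\langle-|I|\rangle[-|I|].\tag{5.1}$$

By induction, all terms but the last are good. The last is an extension of the whole complex and the shift by $[-1]$ of the rest. So it is good.

(2) Let $\ell$ be a positive combination of $N_0$ and the $z'_j$. Let $H^\circ_I$ be a space $\Phi_{m,j}$ of the module in which the $\phi_i^\circ$ with $i\in I$ are used. Only finitely many $j$ will occur, and we take $m$ large for all of them.

Tensor with $J_n$ and apply (H2) to $(\ell+t,N_1,\dots,N_r)$. In the first variable, the Koszul complex computes the kernel of $\ell+t$. The argument using (5.1) now shows that this kernel, on $H_I^\circ\otimes J_n$, has nonnegative weights.

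A Jordan block of $\ell$ of length $n$, centered at weight $\gamma$, contributes a vector of weight $\gamma$ to this kernel. So all centers are nonnegative. The perfect pairing makes them symmetric about zero, and hence zero. Thus $\ell$ satisfies hard Lefschetz on every $H_I^\circ$.

It remains to find the signs. The full descent is a sum of spaces $\bigl(\bigotimes_{i\notin I}B'_i\bigr)\otimes H^\circ_I$, and it is polarized by $\ell+\epsilon\sum N_i$ for every $\epsilon>0$. Rescale a vector by $\epsilon^{\gamma/2}$, where $\gamma$ is the weight of its $B'$-factors.

A matrix entry of $\epsilon N_i$ is then multiplied by $\epsilon^{k/2}$, where $k$ is its degree as a map between the spaces $H^\circ_I$. There are three kinds of entries:

* entries from $B'_i$ to $B'_i$ are functions, so have $k\ge0$;
* entries from $B'_i$ to $Z_i$, and their adjoints, have $k\ge1$, because the generators of the descent of $Z_i$ have positive weight;
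* entries from $Z_i$ to $Z_i$ have $k=2$.

The nonconstant terms of the forms on the $B'_i$ likewise acquire positive powers of $\epsilon$.

The limit as $\epsilon\to0$ is therefore an orthogonal sum of tensor products of the spaces $H^\circ_I$ with descents of the vertex fibers $A_i/\mathfrak mA_i$. It satisfies hard Lefschetz, so it is polarized. The summand without $B'$-factors is the one we want. ∎

## 6. Higgsing to the gauge group

We now prove Theorem 2.2. We may replace $G$ by a central extension by a torus whose derived group is simply connected. Coweights lift, and the slices and residue forms do not change.

### 6.1. The ambient group

**Lemma 6.1.** *There is an embedding $G\subset\Gamma=\prod\mathrm{GL}(V_i)$ with the following properties.*

1. *Some cocharacter $a$ of $T$ is regular in $\Gamma$.*
2. *If $\mu\ne\lambda$ are dominant coweights in the same component for $G$, and $z^\mu\in\overline{\mathrm{Gr}}{}^\lambda_\Gamma$, then $d_\mu<d_\lambda$.*

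*Proof.* For the classical factors take the standard, spin and half-spin representations. For $G_2$ take the seven-dimensional representation, and for $E_6$ take both of dimension $27$. Extend these to $G$ and add a basis of characters. The resulting map is an embedding. Each $V_i$ has distinct weights, which gives (1).

Suppose that $k$ weights of some $V_i$ lie above all the others in the dominance order, and let $\eta$ be their sum. The hypothesis of (2) gives $\langle\eta,\mu\rangle\le\langle\eta,\lambda\rangle$.

For classical factors and $G_2$, these sums include a positive multiple of every fundamental weight, modulo characters. For $E_6$ they include

$$\varpi_1,\ \varpi_3,\ \varpi_4,\ \varpi_5,\ \varpi_6,\ \varpi_2+\varpi_3,\ \varpi_2+\varpi_5.$$

In each case $\rho$ is a combination, with strictly positive coefficients, of a spanning set of such sums. Hence $\langle\rho,\mu\rangle<\langle\rho,\lambda\rangle$. ∎

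The variety $\Gamma/G$ is affine, so it is the closed orbit of a vector $v$ in a representation $M_0$ of $\Gamma$. After conjugating the embedding, we may assume that $v$ has minimal length in its orbit. By [KN], $G$ is then stable under $*$, and

$$(v,\xi v)=0\qquad(\xi\in\operatorname{Lie}\Gamma).\tag{6.1}$$

Write $W'$, $R'$ and $\mathsf F'$ for the objects attached to $(\Gamma,\lambda,\nu)$, using the same cocharacter $a$. Then $W\subset W'$. Put $\delta=\frac12(\dim W'-\dim W)$.

Every representation of $G$ is a summand of the restriction of one of $\Gamma$. It suffices to prove Theorem 2.2 for residue forms $\phi=(\phi_1,\dots,\phi_r)$ of representations of $\Gamma$.

### 6.2. The two differentials

Let $\phi_0=\phi_{M_0,0}$. The constant vector $v$ has weight one and $a$-degree zero.

Since $\nu$ fixes $v$, we have $g^{-1}v=(g^{-1}z^\nu)v$, and $g^{-1}z^\nu\in\Gamma_1$. The coefficient of $z^{-1}$ in an element of $\Gamma_1$ lies in $\operatorname{Lie}\Gamma$. So (6.1) gives

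$$\phi_0(v,v)=0.\tag{6.2}$$

Also $g^{-1}v=z^{-\nu}(z^\nu g^{-1})v$. If $x$ has $\nu$-degree $n>0$, it follows that $(x,g^{-1}v)=O(z^{-n-1})$. Thus $v$ is orthogonal to the massive modes.

Define

$$K(\phi)=\bigoplus_kK_k(\phi),\qquad K_k(\phi)=\mathsf F'(\phi,\Lambda^k\phi_0^\circ).$$

Let $\partial'$ be the wedge product with $v$, and let $\partial$ be contraction with $\phi_0(v,\cdot)$. These operators are $R'$-linear and adjoint. They have weight one and $a$-degree zero, and they anticommute by (6.2). Let $\mathsf H(\phi)$ be the homology of $(K(\phi),\partial)$ at $k=\delta$.

**Proposition 6.2.** *The module $\mathsf H(\phi)$ has a perfect pairing and is eventually polarized by $z_1,\dots,z_r$. Its summand $\mathsf H(\phi^\circ)$, defined by (2.2), is good.*

*Proof.* By Proposition 5.6(2), Lemma 4.2 applies to $\Phi_{m,j}(K(\phi))$. Both differentials act only on the factor $K(\phi)$. Each $a$-degree of $K(\phi)$, tensored with the top line of $U_m$, is a direct summand of some such space. So (4.1) holds on $K(\phi)$ itself. This gives the pairing, and Lemma 4.2 gives the polarization.

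Equation (4.1) also gives quasi-isomorphisms of $R'$-modules

$$(K,\partial)\longleftarrow(\ker\partial',\partial)\longrightarrow(H(\partial'),0).$$

Hence $K(\phi^\circ)$ is quasi-isomorphic to the sum of its homology modules. Its terms $K_k(\phi^\circ)\langle k\rangle[k]$ are good by Proposition 5.6(1). So the complex is good, and so is its summand $\mathsf H(\phi^\circ)\langle\delta\rangle[\delta]$. ∎

### 6.3. The structure sheaf as a summand

Write $K$ and $\mathsf H$ for the modules attached to the empty list.

**Proposition 6.3.** *There is an $R'$-linear map $\iota:\mathsf F\to\mathsf H$ of weight zero such that $\iota^\dagger\iota$ is invertible, where $\iota^\dagger$ is its adjoint.*

*Proof.* Let $Z$ be a free $R'$-module of finite rank carrying $\phi_0^\circ$. Let $\mathcal K=\Lambda^\bullet Z$ be the Koszul complex of $\phi_0(v,\cdot)$. There is a surjection of complexes $q:\mathcal K\otimes\mathsf F'\to K$.

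The functions $\phi_0(v,\cdot)$ are the polar coefficients of the covector $(v,g^{-1}\cdot)$. On $W'$ this covector has constant term $(v,\cdot)$ and no positive powers of $z$. So their zero scheme $Y$ is the locus where $g$ is a loop in $G$.

By Lemma 6.1(2), $Y$ is set-theoretically the union of $W$ and of slices $W^\mu_\nu$ of smaller dimension. At $z^\lambda$, the tangent spaces of $\mathrm{Gr}_\Gamma^\lambda\cap\mathrm{Gr}_G$ and $\mathrm{Gr}_G^\lambda$ agree, because $\operatorname{Lie}G$ is a $T$-stable summand of $\operatorname{Lie}\Gamma$. By homogeneity and transversality, $Y$ agrees with $W$ as a scheme along the open stratum.

Now apply Lemma 2.1(4). The lower cohomology sheaves of $\mathcal K$ do not contribute to its local cohomology in degree $d$. Neither does the kernel of $\mathcal O_Y\to\mathcal O_W$. Thus

$$H_\delta(\mathcal K\otimes\mathsf F')=\mathsf F\langle\delta\rangle,$$

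and $q$ induces a map $\iota:\mathsf F\to\mathsf H$ of weight zero.

Let $I\subset R'$ be the ideal of the complement of the open stratum of $W'$, and let $f\in I$ be homogeneous. Over $R'[f^{-1}]$ the matrix $\phi_0^\circ$ has constant rank. So there is a homogeneous matrix $\psi$ with $\phi_0^\circ\psi\phi_0^\circ=\phi_0^\circ$.

For large $n$, the maps $f^n\Lambda^k\psi$ define a chain map $\tau:K\to\mathcal K\otimes\mathsf F'$ with $q\tau=f^n$. The composite $\tau q$ comes from an endomorphism of $\mathcal K$ which is $f^n$ in degree zero. It therefore acts on $\mathsf F$ by $f^n$.

Consequently a power of $I$ kills the kernel and the cokernel of $\iota$. Since $I$ is stable under $\theta$, a power of $I$ also kills $\ker\iota^\dagger=(\operatorname{im}\iota)^\perp$. So the kernel of $\iota^\dagger\iota$ is $I$-torsion.

But $\mathsf F$ has no $I$-torsion. Indeed, $W$ is Cohen–Macaulay, and $\mathsf A$ meets its boundary in codimension greater than $d$. Thus $\iota^\dagger\iota$ is injective. It preserves the finite-dimensional $a$-degrees, so it is bijective. ∎

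### 6.4. Proof of Theorem 2.2

Let $\phi_i=\phi_{M_i,p_i}$. The map $\iota$ induces

$$\alpha:M_1[z]\otimes\dots\otimes M_r[z]\otimes\mathsf F\longrightarrow\mathsf H(\phi).$$

Let $\beta$ be its adjoint. The composite $\beta\alpha$ is $\phi_1\otimes\dots\otimes\phi_r\otimes\iota^\dagger\iota$. We claim that

$$\mathsf H(\phi)=\operatorname{im}\alpha\oplus\ker\beta.\tag{6.3}$$

If all $p_i\ll0$, then $\mathsf H(\phi)=Q_{M_1,p_1}\otimes\dots\otimes Q_{M_r,p_r}\otimes\mathsf H$. The claim then follows from Proposition 6.3.

Suppose that (6.3) holds for $\phi$, and let $\phi^+$ be obtained by increasing one $p_i$ by one. Then $K(\phi^+)$ is the descent of $K(\phi)$ along $z_i$. The projection and the inclusion induce adjoint maps

$$c:\mathsf H(\phi)\to\mathsf H(\phi^+),\qquad c':\mathsf H(\phi^+)\to\mathsf H(\phi),$$

whose composites are both $z_i$. By Proposition 6.2, Lemma 4.3 applies after $\Phi_{m,j}$. Taking the summand at the top line of $U_m$, we obtain

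$$\mathsf H(\phi^+)=\operatorname{im}c\oplus\ker c'.$$

The map $c'$ identifies $\operatorname{im}c$ with $z_i\mathsf H(\phi)$, and $z_i$ preserves both summands in (6.3). Hence

$$\mathsf H(\phi^+)=c(\operatorname{im}\alpha)\oplus c(\ker\beta)\oplus\ker c'.$$

The map $\beta c'$ is injective on the first summand and kills the other two. This is (6.3) for $\phi^+$.

By (6.3), the image of $\alpha$ is isomorphic to the image of $\beta\alpha$, which is $\mathsf F(\phi)$. Both $\alpha$ and $\beta$ respect the decomposition (2.2). So $\mathsf F(\phi^\circ)$ is a direct summand of $\mathsf H(\phi^\circ)$, which is good by Proposition 6.2. This proves Theorem 2.2, and with it Theorem 1.2. ∎

## 7. The remaining exceptional types

The restriction on $G$ enters only through Lemma 6.1. Part (1) makes the $a$-degrees of $K(\phi)$ finite dimensional and accessible to Lemma 5.4. Part (2) identifies the top local cohomology of the Koszul complex.

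For $F_4$ and $E_8$, every nontrivial representation has a repeated weight, so part (1) fails. For $E_7$, the representation of dimension $56$ satisfies part (1), but our proof of part (2) does not apply to it. Theorem 1.1 holds for these three types, while the estimate $f_\nu=O(u)$ is not established here.
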